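\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The structure of stationary measures for attractive stochastic Ising models in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every stationary measure of the Glauber dynamics of the Ising ferromagnet on $\mathbb{Z}^3$ is a Gibbs measure. This holds at all temperatures and without any assumption of translation invariance. The corresponding statement in dimensions one and two is a theorem of Holley and Stroock from 1977. Our result covers attractive reversible spin systems with non-degenerate finite range rates on graphs of at most cubic volume growth. We construct a positivity preserving semigroup on discrete one-forms, and use it to control all stationary currents at a site by the backward martingale of the spin at that site. As an application, the law of the process approaches the set of Gibbs measures, from any initial condition, outside a set of times of density zero. Examples include random field and diluted ferromagnets, antiferromagnets and the Blume--Capel model.
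\end{abstract}

\section{Introduction}
Let $\beta>0$ and consider the Markov process on $\{-1,1\}^{\mathbb{Z}^d}$ in which the spin $s_x$ changes its sign at rate
\begin{equation}\label{glauber}
\Big(1+\exp\Big(2\beta s_x\sum_{|y-x|=1}s_y\Big)\Big)^{-1}.
\end{equation}
This is the \emph{stochastic Ising model}, or \emph{Glauber dynamics}. Let $(P_t)_{t\geq0}$ be its semigroup. A probability measure $\nu$ is called \emph{stationary} if
\begin{equation*}
\nu P_t=\nu,\quad t\geq 0,
\end{equation*}
that is, if it forms a time-independent entrance law in the sense of Dynkin \cite{Dyn}. We write $\mathcal{I}$ for the set of stationary measures and $\mathcal{G}$ for the set of Gibbs measures of the Ising model at inverse temperature $\beta$. The Gibbs measures are exactly the reversible measures of the process, so $\mathcal{G}\subset\mathcal{I}$. A basic question, which goes back to the beginnings of the subject, is whether
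\begin{equation}\label{question}
\mathcal{I}=\mathcal{G}.
\end{equation}
In physical terms, one asks whether free energy flowing in from infinity can keep the system in a steady state out of equilibrium. We refer to \cite[Chapter IV]{Lig} for an account.

Holley \cite{Hol} proved that, in every dimension, the \emph{translation invariant} elements of $\mathcal{I}$ are Gibbs measures; for extensions see \cite{HiSh,Kun,JKu}. Holley and Stroock \cite{HS} proved \eqref{question} for $d=1,2$ and general finite range potentials. Related results for interacting diffusions can be found in \cite{Fri,BRW}. More recently, Jahnel and K\"oppl \cite{JKo} extended the Holley--Stroock theorem to time-periodic laws, again for $d\leq2$, and pointed out that the method breaks down for $d\geq3$. For ferromagnets, monotonicity also gives \eqref{question} whenever $\mathcal{G}$ is a singleton \cite[Section IV.2]{Lig}. To our knowledge, \eqref{question} has remained open for the model \eqref{glauber} on $\mathbb{Z}^3$ at every temperature below the critical one. The restriction to translation invariant measures is a serious one here, since at low temperature even $\mathcal{G}$ contains measures without this symmetry \cite{Dob}.

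Our main result (Theorem \ref{main}) is that \eqref{question} \emph{holds for $d=3$}. We prove it for attractive reversible systems with finitely many ordered spin values, under the hypotheses $(H1)-(H3)$ below, on every graph of bounded degree whose balls $\Lambda_n$ satisfy
\begin{equation*}
\sum_{n\geq1}\frac{n^2}{|\Lambda_n|}=\infty.
\end{equation*}
Neither the rates nor the measures need to be translation invariant, and no information on the phase diagram is used. For $d\geq4$ we do not decide \eqref{question}. There we only show that a non-Gibbsian stationary measure would have to produce entropy in $\Lambda_n$ at a rate which is superlinear in $n$.

Our argument resembles one of Rezvani Majid and R\"ockner \cite{RR}, who build on \cite{Dyn,Dyn2}. They identify the entrance laws of Ornstein--Uhlenbeck processes by conditioning on the remote past. The Mehler formula reduces the backward martingale of a general observable to that of a \emph{linear} observable, and the convergence of the latter determines the law. We work with the linear observable ``spin at the site $o$''. There is no Mehler formula for spin systems, but a similar role is played by a domination principle (Proposition \ref{hodge}): the time evolution of each local current at $o$ is dominated by the gradient of the time evolution of the spin at $o$. It follows that a non-zero stationary current forces the $n$-th increment of the backward martingale to have variance at least of order $1/(1+\Sigma_n)$, up to summable errors. Here $\Sigma_n$ measures the entropy production in $\Lambda_n$. The argument of Holley and Stroock gives $\Sigma_n=O(n^{d-2})$. For $d=3$ the variances would therefore have an infinite sum, which is impossible for a bounded martingale.

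The domination principle has a well-known counterpart for continuous spins, namely the maximum principle for the Witten Laplacian on one-forms of a ferromagnet, due to Helffer and Sj\"ostrand \cite{HeSj}. In the discrete setting, intertwinings for one birth and death chain are studied in \cite{CJ}, and weights on two-dimensional cells appear in the Bochner methods of \cite{For,BCDP}. What we add is that attractiveness allows us to choose these weights so that the Hodge Laplacian generates a positivity preserving semigroup. The resulting inequality between current, entropy production and variance is similar in spirit to the thermodynamic uncertainty relation \cite{BS}.

Section 2 contains the hypotheses and the approximation by finite systems. In Section 3 we prove the entropy bound, the domination principle and then Theorem \ref{main}. In Section 4 we deduce the long time behaviour for arbitrary initial laws (Theorem \ref{longtime}). Concrete models, including \eqref{glauber}, are treated in Section 5.

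\section{Definitions, hypotheses and approximation}
Let $V$ be the set of sites of an infinite connected graph with degrees at most $\Delta<\infty$. A model of range $r$ on $\mathbb{Z}^d$ corresponds to the graph in which $x,y$ are adjacent if $0<|x-y|_\infty\leq r$. Fix a site $o$, let $\Lambda_n$ be the closed ball of radius $n$ around $o$ in the graph distance, and put $\partial_n:=\Lambda_n\setminus\Lambda_{n-1}$ for $n\geq1$.

Let $q\geq1$ be an integer and $\Omega:=\{0,\dots,q\}^V$, with the product topology and the coordinatewise order. We denote by $\mathscr{P}(\Omega)$ the compact space of probability measures on $\Omega$, by $\nu(f)$ the integral of $f$ with respect to $\nu$, and by $\|\cdot\|$ the supremum norm. A function is \emph{local} if it depends on finitely many spins. For $\eta\in\Omega$, let $\eta^{x\pm}$ be obtained from $\eta$ by replacing $\eta_x$ with $\eta_x\pm1$. This move is \emph{admissible} if $\eta^{x\pm}\in\Omega$. We consider the operator
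\begin{equation*}
Lf(\eta)=\sum_{x\in V}\sum_{\pm}c_x^{\pm}(\eta)\big(f(\eta^{x\pm})-f(\eta)\big),\quad f\text{ local}.
\end{equation*}
Moves which are not admissible have rate $0$, and the corresponding terms are omitted. The following three hypotheses are assumed throughout.
\begin{description}
\item[(H1)] $c_x^\pm$ depend only on the spins at $x$ and at its neighbours, and admissible moves have strictly positive rates. There is $K\geq2$ such that, for all $x$, we have $c_x^\pm\leq K$ and
\begin{equation*}
c_x^\pm(\eta)\leq Kc_x^\pm(\zeta)\quad\text{whenever }\eta_x=\zeta_x.
\end{equation*}
\item[(H2)] (Detailed balance.) There is a real-valued potential $(\Phi_A)$, indexed by the non-empty sets $A$ of pairwise adjacent sites, with $\Phi_A$ depending only on the spins in $A$, such that for $\eta_x<q$
\begin{equation*}
c_x^+(\eta)=e^{-\theta_x(\eta)}c_x^-(\eta^{x+}),\quad\text{where }\ \theta_x(\eta):=\sum_{A\ni x}\big(\Phi_A(\eta^{x+})-\Phi_A(\eta)\big).
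\end{equation*}
\item[(H3)] (Attractiveness.) If $\eta\leq\zeta$ and $\eta_x=\zeta_x$, then $c_x^+(\eta)\leq c_x^+(\zeta)$ and $c_x^-(\eta)\geq c_x^-(\zeta)$.
\end{description}
The next hypothesis is imposed only where we say so.
\begin{description}
\item[(H4)] $\sum_{n\geq1}n^2/|\Lambda_n|=\infty$.
\end{description}

\begin{remark}\label{remhyp}
\emph{(i)} The bounds in $(H1)$ hold if the admissible rates are bounded away from $0$ and $\infty$. Our weaker condition also allows unbounded external fields.\\
\emph{(ii)} $(H4)$ does not depend on $o$, since the ball of radius $n$ around a site at distance $l$ from $o$ lies in $\Lambda_{n+l}$. For finite range models on $\mathbb{Z}^d$ it holds exactly when $d\leq3$.
\end{remark}

By the standard construction \cite[Section I.3]{Lig}, $(H1)$ implies that the closure of $L$ generates a Feller semigroup $(P_t)_{t\geq 0}$ on $C(\Omega)$. As before, $\mathcal{I}$ is the set of its stationary measures. It is non-empty and compact. The set $\mathcal{G}$ of \emph{Gibbs measures} consists of all $\nu\in\mathscr{P}(\Omega)$ such that, for every finite $\Lambda\subset V$, the conditional law of the spins in $\Lambda$ given the other spins is proportional to $\exp(-\sum_{A\cap\Lambda\neq\emptyset}\Phi_A)$. We recall a classical characterization.

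\begin{lemma}\label{gibbs}
$\nu\in\mathcal{G}$ if and only if, for all $x\in V$ and all local $f$,
\begin{equation}\label{db}
\int c_x^+(\eta)f(\eta)\,\nu(d\eta)=\int c_x^-(\eta)f(\eta^{x-})\,\nu(d\eta).
\end{equation}
In this case $\nu\in\mathcal{I}$ and each $P_t$ is self-adjoint on $L^2(\nu)$.
\end{lemma}
\begin{proof}
Take for $f$ the indicator of a configuration $\xi$ on a finite set $\Lambda\ni x$, multiplied by a function of the configuration $\zeta$ outside $\Lambda$. By a monotone class argument, \eqref{db} is equivalent to the almost sure identities
\begin{equation*}
\nu(\xi\mid\zeta)\,c_x^+(\xi\zeta)=\nu(\xi^{x+}\mid\zeta)\,c_x^-(\xi^{x+}\zeta),\quad x\in\Lambda,\ \xi_x<q.
\end{equation*}
Any two configurations on $\Lambda$ are connected by admissible moves. So by $(H2)$ these identities say that $\nu\in\mathcal{G}$. Moreover, \eqref{db} gives for local $f,g$
\begin{equation*}
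\nu(fLg)=-\sum_x\int c_x^+(\eta)\big(f(\eta^{x+})-f(\eta)\big)\big(g(\eta^{x+})-g(\eta)\big)\,\nu(d\eta).
\end{equation*}
Thus $L$ is symmetric on a core, which implies that $\nu$ is reversible, and hence stationary \cite[Section II.5]{Lig}.
\end{proof}

Next we introduce the finite systems. Let $n\geq1$ and $\Omega_n:=\{0,\dots,q\}^{\Lambda_n}$. We write $[\xi]\subset\Omega$ for the cylinder set of $\xi\in\Omega_n$. Functions on $\Omega_n$ are identified with functions on $\Omega$ that depend only on the spins in $\Lambda_n$, and $\mathcal{C}_n$ denotes the space of these. When a rate or a potential is evaluated at $\xi\in\Omega_n$, we extend $\xi$ by $0$ outside $\Lambda_n$. Put
\begin{equation*}
\mu_n(\xi):=\exp\Big(-\sum_{A\cap\Lambda_n\neq\emptyset}\Phi_A(\xi)\Big).
\end{equation*}
A \emph{transition at} $x\in\Lambda_n$ is a pair $e=(\xi,x)$ with $\xi\in\Omega_n$ and $\xi_x<q$. Let $E_n(x)$ be the set of these and $E_n:=\bigcup_{x\in\Lambda_n}E_n(x)$. The endpoints of $e=(\xi,x)$ are $e_-:=\xi$ and $e_+:=\xi^{x+}$, and its rates are $c^+(e):=c_x^+(e_-)$ and $c^-(e):=c_x^-(e_+)$. By $(H2)$,
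\begin{equation}\label{cond}
m(e):=\mu_n(e_-)c^+(e)=\mu_n(e_+)c^-(e)>0.
\end{equation}
A \emph{one-form} is a function $\omega:E_n\to\mathbb{R}$. For $f\in\mathcal{C}_n$ and a one-form $\omega$ define
\begin{equation*}
\nabla f(e):=f(e_+)-f(e_-),\qquad \dv\omega(\xi):=\sum_{e:\,e_-=\xi}c^+(e)\omega(e)-\sum_{e:\,e_+=\xi}c^-(e)\omega(e).
\end{equation*}
With the inner products $\langle f,g\rangle_{\mu}:=\sum_\xi\mu_n(\xi)f(\xi)g(\xi)$ and $\langle\omega,\omega'\rangle_m:=\sum_em(e)\omega(e)\omega'(e)$, identity \eqref{cond} gives
\begin{equation}\label{ibp}
\langle\dv\omega,f\rangle_\mu=-\langle\omega,\nabla f\rangle_m.
\end{equation}
The operator $L_n:=\dv\nabla$ generates the dynamics in $\Lambda_n$ with all other spins frozen at $0$. It is symmetric for $\langle\cdot,\cdot\rangle_\mu$. We set
\begin{equation*}
P_t^n:=\exp(tL_n),\qquad\gamma:=\frac{1}{12K\Delta},\qquad\varepsilon_n:=n\exp(-n/2).
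\end{equation*}
Below, $C$ denotes constants which depend only on $K,\Delta,q$ and the integer $k$, and which may change from line to line. The next lemma is the usual finite speed of propagation.

\begin{lemma}\label{speed}
Let $1\leq k<n$, $f\in\mathcal{C}_k$ and $0\leq t\leq\gamma n$. Then:
\begin{description}
\item[\emph{(i)}] $\sum_{x\in\partial_n}\max_{e\in E_n(x)}|\nabla P_t^nf(e)|\leq C\|f\|\exp(-n/2)$.
\item[\emph{(ii)}] $\|(L-L_n)P_t^nf\|\leq C\|f\|\exp(-n/2)$ and $\|P_tf-P_t^nf\|\leq C\|f\|\varepsilon_n$.
\end{description}
\end{lemma}
\begin{proof}
\emph{(i)}: Attach independent Poisson clocks of rate $2K$ to the sites of $\Lambda_n$, and an independent uniform mark $u\in[0,1]$ to each ring. At a ring at $y$, raise the spin if $u<c_y^+/(2K)$ and lower it if $u>1-c_y^-/(2K)$. This realizes $P^n_t$.

Let $x\in\partial_n$ and $e\in E_n(x)$, and run two copies from $e_-$ and $e_+$ with the same clocks and marks. The first disagreement at a site $y\neq x$ can only be created at a ring at $y$ at which some neighbour of $y$ already disagrees. Hence a disagreement in $\Lambda_k$ at time $t$ requires a self-avoiding path $x=x_0,x_1,\dots,x_l$ with $x_l\in\Lambda_k$, such that the clocks at $x_1,\dots,x_l$ ring at increasing times in $[0,t]$. For a given path this has probability at most $(2Kt)^l/l!$. Necessarily $l\geq n-k$, and at most $|\Lambda_k|\Delta^l$ paths of length $l$ end in $\Lambda_k$. So the sum in \emph{(i)} is at most
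\begin{equation*}
2\|f\|\,|\Lambda_k|\sum_{l\geq n-k}\frac{(2K\Delta t)^l}{l!}\leq2\|f\|\,|\Lambda_k|\,3^{k-n}\exp(6K\Delta t)\leq C\|f\|\exp(-n/2).
\end{equation*}
\emph{(ii)}: On $\mathcal{C}_n$, the operators $L$ and $L_n$ differ only through the rates at the sites of $\partial_n$, and each of these differs by at most $K$. Thus \emph{(i)} gives the first bound. The second follows by integrating $\frac{d}{ds}P_{t-s}P_s^nf=P_{t-s}(L_n-L)P_s^nf$ over $[0,t]$.
\end{proof}

We shall also consider measures that are only known to be stationary inside a ball:
\begin{equation*}
\mathcal{I}_n:=\{\nu\in\mathscr{P}(\Omega)\mid\nu(Lf)=0\text{ for all }f\in\mathcal{C}_n\}.
\end{equation*}
These sets decrease in $n$ and contain $\mathcal{I}$. If $\nu\in\mathcal{I}_n$, then $\frac{d}{dt}\nu(P_t^nf)=\nu((L_n-L)P_t^nf)$. Hence, for $f$ and $t$ as in Lemma \ref{speed},
\begin{equation}\label{almost}
|\nu(P_t^nf)-\nu(f)|\leq C\|f\|\varepsilon_n.
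\end{equation}
Letting $n\to\infty$ and using Lemma \ref{speed} \emph{(ii)}, we see that $\mathcal{I}=\bigcap_n\mathcal{I}_n$.

\section{Stationary measures and their currents}
Let $\nu\in\mathscr{P}(\Omega)$. For $e\in E_n(x)$ define
\begin{equation*}
p^+(e):=\int_{[e_-]}c_x^+\,d\nu,\qquad p^-(e):=\int_{[e_+]}c_x^-\,d\nu,
\end{equation*}
and the \emph{current} $j(e):=p^+(e)-p^-(e)$ and \emph{activity} $a(e):=p^+(e)+p^-(e)$. For $f\in\mathcal{C}_n$ we then have
\begin{equation}\label{identities}
\nu(Lf)=\sum_{e\in E_n}j(e)\nabla f(e),\qquad\nu\big(L(f^2)-2fLf\big)=\sum_{e\in E_n}a(e)\big(\nabla f(e)\big)^2.
\end{equation}
If $x\in\Lambda_{n-1}$, then $c_x^\pm\in\mathcal{C}_n$, so that
\begin{equation}\label{interior}
p^+(e)=\nu[e_-]\,c^+(e),\qquad p^-(e)=\nu[e_+]\,c^-(e),\qquad e\in E_n(x).
\end{equation}
We measure the entropy production of $\nu$ in $\Lambda_n$ by
\begin{equation*}
\Sigma_n:=\sum_{x\in\Lambda_n}\sigma_n(x),\quad\text{where }\ \sigma_n(x):=\sum_{e\in E_n(x)}\frac{j(e)^2}{a(e)}\quad\text{and}\quad\frac00:=0.
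\end{equation*}

\begin{remark}\label{mono}
When the volume is enlarged, $j(e)$ and $a(e)$ are the sums of the currents and activities of all transitions that restrict to $e$. Since $(\sum j)^2/\sum a\leq\sum j^2/a$, both $\sigma_n(x)$ and $\Sigma_n$ are non-decreasing in $n$. The same comparison applies to nested balls with different centres. Hence the divergence of $\sum_n(1+\Sigma_n)^{-1}$ does not depend on $o$.
\end{remark}

The following lemma is a quantitative form of the free energy argument of Holley and Stroock \cite{HS}. It does not use $(H3)$.

\begin{lemma}\label{entropy}
Let $C_0:=2K(\log K)^2$, $n\geq1$ and $\nu\in\mathcal{I}_{4n}$. Then $\Sigma_n\leq C_0|\Lambda_{4n}|/n^2$.
\end{lemma}
\begin{proof}
Let $1\leq l\leq4n$. If $\nu[\xi]=0$ for some $\xi\in\Omega_l$, then $\nu(L\one_{[\xi]})=0$ and the positivity of the rates imply $\nu[\xi']=0$ for every $\xi'\in\Omega_l$ one move away from $\xi$. Iterating would give $\nu(\Omega)=0$. So we can define $f\in\mathcal{C}_l$ by $f(\xi):=\log(\nu[\xi]/\mu_l(\xi))$. By \eqref{cond},
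\begin{equation*}
\nabla f(e)=\log\frac{\nu[e_+]\,c^-(e)}{\nu[e_-]\,c^+(e)}=-\log\frac{p^+(e)}{p^-(e)}+R(e),\quad e\in E_l(x).
\end{equation*}
Here $R(e)=0$ for $x\in\Lambda_{l-1}$ by \eqref{interior}, and $|R(e)|\leq2\log K$ for $x\in\partial_l$ by $(H1)$. We use $\nu(Lf)=0$, \eqref{identities} and the inequality $(u-w)\log(u/w)\geq2(u-w)^2/(u+w)$ for $u,w>0$. They give
\begin{equation*}
2\Sigma_l\leq\sum_{e\in E_l}j(e)\log\frac{p^+(e)}{p^-(e)}=\sum_{e\in E_l}j(e)R(e)\leq2\log K\sum_{x\in\partial_l}\sum_{e\in E_l(x)}|j(e)|.
\end{equation*}
Put $\delta_l:=\sum_{x\in\partial_l}\sigma_l(x)$. Since $\sum_{e\in E_l(x)}a(e)\leq2K$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{flux}
\Sigma_l^2\leq C_0\,|\partial_l|\,\delta_l.
\end{equation}
Let $D_l:=\delta_1+\dots+\delta_l$. By Remark \ref{mono}, $D_l\leq\Sigma_l$. If $D_{2n}>0$, then for $2n<l\leq4n$
\begin{equation*}
\frac1{D_{l-1}}-\frac1{D_l}=\frac{\delta_l}{D_{l-1}D_l}\geq\frac{\delta_l}{\Sigma_l^2}\geq\frac1{C_0|\partial_l|}.
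\end{equation*}
By Cauchy--Schwarz, $\sum_{i<l\leq2i}|\partial_l|^{-1}\geq i^2/|\Lambda_{2i}|$ for every $i\geq1$. Summing over $l$ we therefore get $D_{2n}\leq C_0|\Lambda_{4n}|/(4n^2)$, which is also true if $D_{2n}=0$. Finally, by Remark \ref{mono} and \eqref{flux},
\begin{equation*}
\frac{n^2}{|\Lambda_{2n}|}\,\Sigma_n^2\leq\sum_{n<l\leq2n}\frac{\Sigma_l^2}{|\partial_l|}\leq C_0D_{2n}\leq\frac{C_0^2|\Lambda_{4n}|}{4n^2},
\end{equation*}
and the assertion follows.
\end{proof}

On $\mathbb{Z}^3$, Lemma \ref{entropy} still allows $\Sigma_n$ to grow linearly. To exclude this we need the following domination principle, which is the only place where $(H3)$ enters.

\begin{proposition}\label{hodge}
For each $n\geq1$ there is a semigroup $(U_t)_{t\geq0}$ of linear maps on $\mathbb{R}^{E_n}$, given by matrices with non-negative entries, such that
\begin{equation}\label{intertwine}
U_t\nabla=\nabla P_t^n\qquad\text{and}\qquad\dv U_t=P_t^n\dv.
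\end{equation}
In particular, if $\varphi\in\mathcal{C}_n$ and $0\leq\omega\leq\nabla\varphi$, then $\omega_t:=U_t\omega$ satisfies
\begin{equation}\label{dominate}
\dv\omega_t=P_t^n\dv\omega\qquad\text{and}\qquad0\leq\omega_t\leq\nabla P_t^n\varphi.
\end{equation}
\end{proposition}
\begin{proof}
Order the sites of $\Lambda_n$ in any way. A \emph{square} is a triple $Q=(\xi,x,y)$ with $\xi\in\Omega_n$, $x<y$ in $\Lambda_n$ and $\xi_x,\xi_y<q$. Its corners are $\xi^{00}:=\xi$, $\xi^{10}:=\xi^{x+}$, $\xi^{01}:=\xi^{y+}$ and $\xi^{11}:=(\xi^{x+})^{y+}$. Its sides are the transitions
\begin{equation*}
e_1:=(\xi^{00},x),\qquad e_2:=(\xi^{10},y),\qquad e_3:=(\xi^{00},y),\qquad e_4:=(\xi^{01},x).
\end{equation*}
Thus $e_1,e_2$ and $e_3,e_4$ are the two increasing paths from $\xi^{00}$ to $\xi^{11}$. Define
\begin{equation*}
\curl\omega(Q):=\omega(e_1)+\omega(e_2)-\omega(e_3)-\omega(e_4),
\end{equation*}
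so that $\curl\nabla f=0$ for all $f$. To the corners we attach the weights
\begin{align*}
w_{00}&:=\mu_n(\xi^{00})\,c^+(e_1)\,c^+(e_3),&w_{10}&:=\mu_n(\xi^{10})\,c^-(e_1)\,c^+(e_2),\\
w_{11}&:=\mu_n(\xi^{11})\,c^-(e_2)\,c^-(e_4),&w_{01}&:=\mu_n(\xi^{01})\,c^-(e_3)\,c^+(e_4).
\end{align*}
By $(H3)$ we have $c^+(e_2)\geq c^+(e_3)$ and $c^-(e_1)\geq c^-(e_4)$. Together with \eqref{cond} this gives
\begin{align*}
w_{10}&=m(e_1)\,c^+(e_2)\geq m(e_1)\,c^+(e_3)=w_{00},\\
w_{10}&=m(e_2)\,c^-(e_1)\geq m(e_2)\,c^-(e_4)=w_{11}.
\end{align*}
Exchanging the roles of $x$ and $y$, we get the same lower bounds for $w_{01}$. Hence
\begin{equation}\label{sandwich}
W(Q):=\max(w_{00},w_{11})\leq\min(w_{10},w_{01}).
\end{equation}
Define a symmetric bilinear form on one-forms by
\begin{equation*}
\mathcal{E}(\omega,\omega'):=\langle\dv\omega,\dv\omega'\rangle_\mu+\sum_QW(Q)\curl\omega(Q)\curl\omega'(Q),
\end{equation*}
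and let $B$ be the linear map with $\langle B\omega,\omega'\rangle_m=-\mathcal{E}(\omega,\omega')$ for all $\omega,\omega'$. We put $U_t:=\exp(tB)$.

By $\curl\nabla=0$ and \eqref{ibp},
\begin{equation*}
\langle B\nabla f,\omega'\rangle_m=-\langle L_nf,\dv\omega'\rangle_\mu=\langle\nabla L_nf,\omega'\rangle_m,
\end{equation*}
so $B\nabla=\nabla L_n$. Since $B$ and $L_n$ are symmetric, taking adjoints gives $\dv B=L_n\dv$. These two identities imply \eqref{intertwine}.

It remains to show that the off-diagonal entries of $B$ are non-negative. For then $B+bI$ has non-negative entries for large $b$, and so does $U_t=\exp(-tb)\exp(t(B+bI))$. Thus we have to check that $\mathcal{E}(\one_e,\one_{e'})\leq0$ for $e\neq e'$. Note that
\begin{equation*}
\dv\one_e=c^+(e)\one_{e_-}-c^-(e)\one_{e_+},
\end{equation*}
and that distinct transitions have at most one common endpoint. There are three cases.

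\emph{(a) $e$ and $e'$ have no common endpoint.} The divergence term vanishes. In any square containing both, they are opposite sides, $\{e_1,e_4\}$ or $\{e_2,e_3\}$. These enter the curl with opposite signs, so the contribution is $-W(Q)\leq0$.

\emph{(b) $e$ and $e'$ have a common endpoint and are transitions at the same site.} Then, say, $e_+=e'_-$, and no square contains both. Hence $\mathcal{E}(\one_e,\one_{e'})=-\mu_n(e_+)c^-(e)c^+(e')\leq0$.

\emph{(c) $e$ and $e'$ have a common endpoint and are transitions at different sites.} Since $\Omega_n$ is a product set, they are adjacent sides of exactly one square $Q$. We obtain
\begin{equation*}
\mathcal{E}(\one_e,\one_{e'})=
\begin{cases}
w_{00}-W(Q)&\text{if }\{e,e'\}=\{e_1,e_3\},\\
w_{11}-W(Q)&\text{if }\{e,e'\}=\{e_2,e_4\},\\
W(Q)-w_{10}&\text{if }\{e,e'\}=\{e_1,e_2\},\\
W(Q)-w_{01}&\text{if }\{e,e'\}=\{e_3,e_4\}.
\end{cases}
\end{equation*}
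All four numbers are non-positive by \eqref{sandwich}.
\end{proof}

Before stating the main result, we introduce the martingale behind its proof. Let $\varphi(\eta):=\eta_o$ and
\begin{equation*}
v(t):=\nu\big((P_t\varphi)^2\big)\in[0,q^2],\quad t\geq0.
\end{equation*}
If $\nu\in\mathcal{I}$ and $(X_t)_{t\in\mathbb{R}}$ is the stationary process with marginal $\nu$, then
\begin{equation*}
M_t:=\mathbb{E}\big[\varphi(X_0)\mid X_s,\ s\leq-t\big]=P_t\varphi(X_{-t}),\quad t\geq0,
\end{equation*}
is a bounded backward martingale, and $v(s)-v(t)=\mathbb{E}[(M_s-M_t)^2]$ for $s\leq t$. We shall bound these increments from below in terms of the currents at $o$. Working with the function $v$ allows us to cover the sets $\mathcal{I}_N$ at the same time.

\begin{theorem}\label{main}
Assume $(H1)-(H3)$.\\
\emph{a)} If $(H4)$ holds, in particular for finite range models on $\mathbb{Z}^3$, then
\begin{equation*}
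\mathcal{I}=\mathcal{G}.
\end{equation*}
\emph{b)} Even without $(H4)$, every $\nu\in\mathcal{I}$ with $\sum_{n\geq1}(1+\Sigma_n)^{-1}=\infty$ belongs to $\mathcal{G}$.\\
\emph{c)} For each $k\geq1$ there is $C=C(k,K,\Delta,q)$ such that for all $N>k$, $\nu\in\mathcal{I}_N$ and $\bar e\in E_k(o)$
\begin{equation}\label{key}
j(\bar e)^2\sum_{n=k+1}^N\frac1{1+\Sigma_n}\leq C.
\end{equation}
\end{theorem}
\begin{proof}
We first prove c) by means of three claims. Fix $k,N,\nu,\bar e$ as in c). For $k<n\leq N$ put
\begin{equation*}
\varphi_t^n:=P_t^n\varphi,\qquad G_n(t):=\sum_{e\in E_n}a(e)\big(\nabla\varphi_t^n(e)\big)^2.
\end{equation*}

\medskip\noindent
\emph{Claim (i). For $0\leq t\leq\gamma n$ we have $|j(\bar e)|\leq\big(\Sigma_nG_n(t)\big)^{1/2}+C\varepsilon_n$.}

\smallskip\noindent
\emph{Proof}: Let $\psi:=c_o^+\one_{[\bar e_-]}-c_o^-\one_{[\bar e_+]}$. Then $\psi\in\mathcal{C}_k$, $\|\psi\|\leq K$ and $\nu(\psi)=j(\bar e)$. Let $\omega$ be the indicator of the set of those $e\in E_n(o)$ for which $e_-$ agrees with $\bar e_-$ on $\Lambda_k$. Then
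\begin{equation*}
\dv\omega=\psi\qquad\text{and}\qquad0\leq\omega\leq\one_{E_n(o)}=\nabla\varphi.
\end{equation*}
Let $\omega_t$ be as in Proposition \ref{hodge}. By \eqref{almost} and \eqref{dominate}, $j(\bar e)$ differs by at most $C\varepsilon_n$ from
\begin{equation*}
\nu(P_t^n\psi)=\nu(\dv\omega_t)=\sum_{e\in E_n}\omega_t(e)\Big(\nu[e_-]\,c^+(e)-\nu[e_+]\,c^-(e)\Big).
\end{equation*}
For transitions at $x\in\Lambda_{n-1}$ the bracket equals $j(e)$, by \eqref{interior}. For transitions at $x\in\partial_n$ it differs from $j(e)$ by at most $K(\nu[e_-]+\nu[e_+])$, and the sum of these bounds over $E_n(x)$ is at most $2K$. Since $0\leq\omega_t\leq\nabla\varphi_t^n$, we obtain
\begin{equation*}
|j(\bar e)|\leq\sum_{e\in E_n}|j(e)|\,\nabla\varphi_t^n(e)+2K\sum_{x\in\partial_n}\max_{e\in E_n(x)}\nabla\varphi_t^n(e)+C\varepsilon_n.
\end{equation*}
Apply the Cauchy--Schwarz inequality with weights $a(e)$ to the first term, and Lemma \ref{speed} \emph{(i)} to the second. This proves Claim \emph{(i)}.

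\medskip\noindent
\emph{Claim (ii). We have}
\begin{equation*}
\int_{\gamma(n-1)}^{\gamma n}G_n(t)\,dt\leq v\big(\gamma(n-1)\big)-v(\gamma n)+C\varepsilon_n.
\end{equation*}
\emph{Proof}: Since $(\varphi_t^n)^2\in\mathcal{C}_n$ and $\nu\in\mathcal{I}_n$, the second identity in \eqref{identities} gives
\begin{equation*}
G_n(t)=-2\nu\big(\varphi_t^nL\varphi_t^n\big)=-\frac{d}{dt}\nu\big((\varphi_t^n)^2\big)-2\nu\big(\varphi_t^n(L-L_n)\varphi_t^n\big).
\end{equation*}
Let $t\leq\gamma n$, and recall that $\varphi_t^n$ and $P_t\varphi$ take values in $[0,q]$. By Lemma \ref{speed} \emph{(ii)}, the last term has modulus at most $C\varepsilon_n$, and also $|\nu((\varphi_t^n)^2)-v(t)|\leq C\varepsilon_n$. Integration in $t$ proves Claim \emph{(ii)}.

\medskip\noindent
\emph{Claim (iii). Inequality \eqref{key} holds.}

\smallskip\noindent
\emph{Proof}: Square the inequality of Claim \emph{(i)} and divide by $1+\Sigma_n$. As $\varepsilon_n\leq1$, this yields
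\begin{equation*}
\frac{j(\bar e)^2}{1+\Sigma_n}\leq2G_n(t)+C\varepsilon_n,\quad0\leq t\leq\gamma n.
\end{equation*}
Integrating over $[\gamma(n-1),\gamma n]$ and using Claim \emph{(ii)}, we get
\begin{equation*}
\frac{\gamma\,j(\bar e)^2}{1+\Sigma_n}\leq2\Big(v\big(\gamma(n-1)\big)-v(\gamma n)\Big)+C\varepsilon_n.
\end{equation*}
Now sum over $k<n\leq N$. The differences telescope to at most $q^2$, and $\sum_n\varepsilon_n<\infty$. Hence Claim \emph{(iii)}, and with it c), is proved.

\medskip
Next let $\nu$ be as in b). Letting $N\to\infty$ in \eqref{key}, we find $j(\bar e)=0$ for all $k\geq1$ and $\bar e\in E_k(o)$. This is \eqref{db} for $x=o$ and $f=\one_{[\xi]}$, where $\xi\in\Omega_k$ and $\xi_o<q$. If $\xi_o=q$, both sides of \eqref{db} vanish. So \eqref{db} holds at $x=o$ for all local $f$. By Remark \ref{mono}, every site can play the role of $o$. Hence $\nu\in\mathcal{G}$ by Lemma \ref{gibbs}, which proves b).

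Finally, assume $(H4)$ and let $\nu\in\mathcal{I}$. For $n\geq1$ and $4n\leq l<4n+4$ we have $l^2/|\Lambda_l|\leq64n^2/|\Lambda_{4n}|$. Therefore $\sum_nn^2/|\Lambda_{4n}|=\infty$. By Lemma \ref{entropy},
\begin{equation*}
\sum_{n\geq1}\frac1{1+\Sigma_n}\geq\frac12\sum_{n\geq1}\min\Big(1,\frac{n^2}{C_0|\Lambda_{4n}|}\Big)=\infty,
\end{equation*}
so $\nu\in\mathcal{G}$ by b). The inclusion $\mathcal{G}\subset\mathcal{I}$ is part of Lemma \ref{gibbs}. This proves a).
\end{proof}

\begin{remark}
\emph{(i)} The extreme points of $\mathcal{G}$ are the Gibbs measures which are trivial on the spatial tail $\sigma$-algebra, and every Gibbs measure is a unique mixture of these \cite[Theorems 7.7 and 7.26]{Geo}; see also \cite{Dyn}. So under $(H4)$ the extremal stationary measures are exactly the tail trivial Gibbs measures, and every stationary version of the process is time reversible.\\
\emph{(ii)} Since $\Sigma_n$ is non-decreasing, b) shows that any $\nu\in\mathcal{I}\setminus\mathcal{G}$ satisfies $\Sigma_n/n\to\infty$. On $\mathbb{Z}^d$ with $d\geq4$ this is compatible with the bound $\Sigma_n=O(n^{d-2})$ of Lemma \ref{entropy}, which is why a) stops at dimension three.
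\end{remark}

\section{An application: approach to the Gibbs measures from arbitrary initial laws}
Theorem \ref{main} shows at once that all limit points of the time averages of $\lambda P_t$, $\lambda\in\mathscr{P}(\Omega)$, are Gibbs measures. We now prove the stronger statement that the laws $\lambda P_t$ themselves are close to $\mathcal{G}$ at most times. Let $\rho$ be a metric for the weak topology on $\mathscr{P}(\Omega)$.

\begin{theorem}\label{longtime}
Assume $(H1)-(H4)$.\\
\emph{a)} We have
\begin{equation*}
\lim_{T\to\infty}\ \sup_{\lambda\in\mathscr{P}(\Omega)}\ \frac1T\int_0^T\rho(\lambda P_t,\mathcal{G})\,dt=0.
\end{equation*}
In particular, for every $\lambda$ there is a set of times of density zero outside of which $\rho(\lambda P_t,\mathcal{G})\to0$ as $t\to\infty$.\\
\emph{b)} Let $(X_t)_{t\geq0}$ be the process with an arbitrary initial law. Almost surely, every limit point of $\frac1T\int_0^T\delta_{X_t}\,dt$ as $T\to\infty$ is a Gibbs measure.
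\end{theorem}
\begin{proof}
a): Let $T_i\to\infty$ and $\lambda_i\in\mathscr{P}(\Omega)$, and define probability measures on $\mathscr{P}(\Omega)$ by
\begin{equation*}
\Pi_i:=\frac1{T_i}\int_0^{T_i}\delta_{\lambda_iP_t}\,dt.
\end{equation*}
The space $\mathscr{P}(\Omega)$ is compact and $\rho(\cdot,\mathcal{G})$ is continuous. So it suffices to show that every limit point $\Pi$ of $(\Pi_i)$ is concentrated on $\mathcal{G}$.

For $s\geq0$ the map $\lambda\mapsto\lambda P_s$ is continuous, and it changes $\Pi_i$ by at most $2s/T_i$ in total variation. Hence it preserves $\Pi$. The barycentre $\nu:=\int\lambda\,\Pi(d\lambda)$ is therefore stationary. By Theorem \ref{main} and Lemma \ref{gibbs}, $(P_s)$ is a self-adjoint contraction semigroup on $L^2(\nu)$. For local $f$ and $s>0$, the spectral theorem now gives
\begin{equation*}
\int|\lambda(Lf)|\,\Pi(d\lambda)=\int|\lambda(P_sLf)|\,\Pi(d\lambda)\leq\|P_sLf\|_{L^2(\nu)}\leq\frac{\|f\|}{s}.
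\end{equation*}
Let $s\to\infty$, and let $f$ run through the countably many indicators of cylinder sets. We conclude that $\Pi$-almost every $\lambda$ lies in $\bigcap_n\mathcal{I}_n=\mathcal{I}=\mathcal{G}$. The second assertion follows, since a bounded non-negative function whose Ces\`aro means tend to $0$ converges to $0$ outside a set of density zero.

b): For local $f$, the process $Z_t:=f(X_t)-f(X_0)-\int_0^tLf(X_s)\,ds$ is a martingale, and $|Z_t-Z_s|\leq2\|f\|+\|Lf\|$ for $|t-s|\leq1$. By the strong law for martingales with bounded increments, $Z_T/T\to0$ almost surely. Hence, almost surely, $\frac1T\int_0^TLf(X_s)\,ds\to0$ for all indicators $f$ of cylinder sets. On this event every limit point belongs to $\bigcap_n\mathcal{I}_n=\mathcal{G}$.
\end{proof}

\begin{remark}
For translation invariant rates and initial laws, convergence to $\mathcal{G}$ without exceptional times was proved in \cite{Hol}. In our generality we do not know whether the exceptional times can be removed. If $(\nu_t)_{t\in\mathbb{R}}$ is a time-periodic entrance law, then by a) the continuous periodic function $t\mapsto\rho(\nu_t,\mathcal{G})$ has mean zero. So the entrance law consists of a single Gibbs measure. This is the conclusion obtained in \cite{JKo} for $d\leq2$, where attractiveness is not needed.
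\end{remark}

\section{Examples}
We consider first homogeneous and disordered magnets on $\mathbb{Z}^3$, and then finite systems which are driven at their boundary. In this section $V=\mathbb{Z}^3$, and $x,y$ are adjacent if $0<|x-y|_\infty\leq r$. Then $|\Lambda_n|=(2rn+1)^3$, so $(H4)$ holds. The other hypotheses are checked by the following lemma.

\begin{lemma}\label{rates}
Let $\Phi_{\{x,y\}}(\eta)=-J_{xy}\eta_x\eta_y$ for adjacent $x,y$, where $0\leq J_{xy}=J_{yx}\leq J<\infty$. Let $\Phi_{\{x\}}(\eta)=u_x(\eta_x)$ with arbitrary functions $u_x:\{0,\dots,q\}\to\mathbb{R}$, and let all other $\Phi_A$ vanish. For $\eta_x<q$ put
\begin{equation*}
c_x^+(\eta):=g(\theta_x(\eta)),\qquad c_x^-(\eta^{x+}):=g(-\theta_x(\eta)),
\end{equation*}
where $g(z)=(1+e^z)^{-1}$ (Glauber rates) or $g(z)=\min(1,e^{-z})$ (Metropolis rates). Then $(H1)-(H3)$ hold.
\end{lemma}
\begin{proof}
$(H2)$ follows from $g(z)=e^{-z}g(-z)$. We have
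\begin{equation*}
\theta_x(\eta)=u_x(\eta_x+1)-u_x(\eta_x)-\sum_yJ_{xy}\eta_y.
\end{equation*}
For fixed $\eta_x$, this is non-increasing in the other spins and varies by at most $q\Delta J$. Since $g$ is non-increasing, $(H3)$ holds. Since $0<g\leq1$ and $\log g$ is $1$-Lipschitz, $(H1)$ holds with $K=\max(2,e^{q\Delta J})$.
\end{proof}

\subsection{Magnets on the cubic lattice}
Let $q=1$ and $s_x:=2\eta_x-1$. Up to constants, the formal Hamiltonian
\begin{equation*}
-\beta\sum_{\{x,y\}}I_{xy}s_xs_y-\sum_xh_xs_x,
\end{equation*}
with bounded finite range couplings $I_{xy}\geq0$ and arbitrary real fields $h_x$, has the form required in Lemma \ref{rates}, with $J_{xy}=4\beta I_{xy}$. Hence $\mathcal{I}=\mathcal{G}$, and Theorem \ref{longtime} applies, for Glauber and Metropolis rates in each of the following cases.
\begin{description}
\item[\emph{(i)}] The nearest neighbour Ising ferromagnet at every $\beta$. With Glauber rates and $h_x=0$ this is the process \eqref{glauber}, so \eqref{question} is proved for $d=3$.
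\item[\emph{(ii)}] The random field Ising model and diluted ferromagnets, for \emph{every} realization of the disorder. Gaussian fields are allowed. Here the rates are not translation invariant, and on $\mathbb{Z}^3$ several Gibbs measures do occur \cite{BK}.
\item[\emph{(iii)}] The nearest neighbour antiferromagnet in an arbitrary field. Reversing the spins on the odd sublattice turns it, together with its dynamics, into a ferromagnet of the above form.
\end{description}
For $q\geq2$ and $s_x:=\eta_x-q/2$, Lemma \ref{rates} covers ferromagnets of higher spin with any single site potential, where spins change by one unit at a time. The case $q=2$ includes the Blume--Capel model for all values of the temperature, the crystal field and the magnetic field.

\subsection{Systems driven at the boundary}
Take any of these models and $N\geq2$. Consider a Markov chain on $\Omega_{N+1}$ in which the spins in $\Lambda_N$ move with the rates $c_x^\pm$, while all other moves change only spins in $\partial_{N+1}$. The latter moves are arbitrary: they may be non-local, irreversible and as fast as we like. Every stationary law of this chain, with the spins outside $\Lambda_{N+1}$ set to $0$, belongs to $\mathcal{I}_N$. By Lemma \ref{entropy}, $\Sigma_n\leq C_0(9r)^3n$ for $4n\leq N$. Hence \eqref{key}, together with the trivial bound $|j|\leq K$, gives
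\begin{equation*}
\max_{e\in E_k(o)}|j(e)|\leq\frac{C}{\sqrt{\log N}},
\end{equation*}
with $C$ depending only on $k$ and on the model in the bulk. So in three dimensions detailed balance is restored at the centre of a large ferromagnet, uniformly over all ways of driving its boundary, even in the regime of phase coexistence.

\begin{thebibliography}{99}

\bibitem{BS}
A.~C. Barato and U.~Seifert.
\newblock Thermodynamic uncertainty relation for biomolecular processes.
\newblock {\em Phys. Rev. Lett.}, 114:158101, 2015.

\bibitem{BRW}
V.~I. Bogachev, M.~R\"ockner, and F.-Y. Wang.
\newblock Invariance implies {G}ibbsian: some new results.
\newblock {\em Comm. Math. Phys.}, 248:335--355, 2004.

\bibitem{BCDP}
A.-S. Boudou, P.~Caputo, P.~Dai~Pra, and G.~Posta.
\newblock Spectral gap estimates for interacting particle systems via a {B}ochner-type identity.
\newblock {\em J. Funct. Anal.}, 232:222--258, 2006.

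\bibitem{BK}
J.~Bricmont and A.~Kupiainen.
\newblock Phase transition in the 3d random field {I}sing model.
\newblock {\em Comm. Math. Phys.}, 116:539--572, 1988.

\bibitem{CJ}
D.~Chafa\"{\i} and A.~Joulin.
\newblock Intertwining and commutation relations for birth--death processes.
\newblock {\em Bernoulli}, 19:1855--1879, 2013.

\bibitem{Dob}
R.~L. Dobrushin.
\newblock Gibbs state describing coexistence of phases for a three-dimensional {I}sing model.
\newblock {\em Theory Probab. Appl.}, 17(4):582--600, 1973.

\bibitem{Dyn}
E.~B. Dynkin.
\newblock Sufficient statistics and extreme points.
\newblock {\em Ann. Probab.}, 6(5):705--730, 1978.

\bibitem{Dyn2}
E.~B. Dynkin.
\newblock Three classes of infinite-dimensional diffusions.
\newblock {\em J. Funct. Anal.}, 86(1):75--110, 1989.

\bibitem{For}
R.~Forman.
\newblock Bochner's method for cell complexes and combinatorial {R}icci curvature.
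\newblock {\em Discrete Comput. Geom.}, 29:323--374, 2003.

\bibitem{Fri}
J.~Fritz.
\newblock Stationary measures of stochastic gradient systems, infinite lattice models.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 59:479--490, 1982.

\bibitem{Geo}
H.-O. Georgii.
\newblock {\em Gibbs measures and phase transitions}.
\newblock De Gruyter, Berlin, second edition, 2011.

\bibitem{HeSj}
B.~Helffer and J.~Sj\"ostrand.
\newblock On the correlation for {K}ac-like models in the convex case.
\newblock {\em J. Statist. Phys.}, 74:349--409, 1994.

\bibitem{HiSh}
Y.~Higuchi and T.~Shiga.
\newblock Some results on {M}arkov processes of infinite lattice spin systems.
\newblock {\em J. Math. Kyoto Univ.}, 15:211--229, 1975.

\bibitem{Hol}
R.~Holley.
\newblock Free energy in a {M}arkovian model of a lattice spin system.
\newblock {\em Comm. Math. Phys.}, 23(2):87--99, 1971.

\bibitem{HS}
R.~A. Holley and D.~W. Stroock.
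\newblock In one and two dimensions, every stationary measure for a stochastic {I}sing model is a {G}ibbs state.
\newblock {\em Comm. Math. Phys.}, 55(1):37--45, 1977.

\bibitem{JKo}
B.~Jahnel and J.~K\"oppl.
\newblock On the long-time behaviour of reversible interacting particle systems in one and two dimensions.
\newblock {\em Probab. Math. Phys.}, 6(2):479--503, 2025.

\bibitem{JKu}
B.~Jahnel and C.~K\"ulske.
\newblock Attractor properties for irreversible and reversible interacting particle systems.
\newblock {\em Comm. Math. Phys.}, 366:139--172, 2019.

\bibitem{Kun}
H.~K\"unsch.
\newblock Non reversible stationary measures for infinite interacting particle systems.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 66:407--424, 1984.

\bibitem{Lig}
T.~M. Liggett.
\newblock {\em Interacting particle systems}.
\newblock Springer-Verlag, New York, 1985.

\bibitem{RR}
N.~Rezvani~Majid and M.~R\"ockner.
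\newblock The structure of entrance laws for time-inhomogeneous {O}rnstein--{U}hlenbeck processes with {L}\'evy noise in {H}ilbert spaces.
\newblock arXiv preprint, 2015.

\end{thebibliography}
\end{document}
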